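\documentclass[a4paper,10pt]{article}

\usepackage{amsthm,amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,width=160mm,top=27mm,bottom=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pt}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vare}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\diver}{\operatorname{div}}

\begin{document}

\title{Sonic traveling waves and the range of speeds for the Gross--Pitaevskii equation via semivirial identities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider finite energy traveling waves of the Gross--Pitaevskii equation, that is, solutions of
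\begin{align}\label{abs}
ic\,\pt_x\psi+\Delta\psi+(1-|\psi|^2)\psi=0\tag{TW}
\end{align}
on $\R_x\times\R_y^{N-1}$. Nonconstant solutions do not exist above the speed of sound $\sqrt2$, and for $N\geq3$ they exist at every speed in $(0,\sqrt2)$. At the speed of sound there are none when $N=2$, and the question has been left open for $N\geq3$. We prove the following.
\begin{itemize}
\item For $N\geq4$, \eqref{abs} has a nonconstant solution with $c=\sqrt2$. It is a limit of subsonic ground states, and the admissible speeds are exactly those in $(0,\sqrt2]$.
\item Sonic waves also exist for general nonlinearities when $N\geq4$, and for a class of defocusing nonlinearities when $N=3$.
\item For $N=2$, \eqref{abs} has a nonconstant solution for every $c\in(0,\sqrt2)$, and not only for almost every $c$.
\end{itemize}
The proofs adapt the \textit{semivirial} method for the focusing NLS on $\R^d\times\T$. Dilating only the variables transverse to the motion reduces the action to the transverse kinetic energy, and we show that this quantity controls the full energy. The sonic problem for \eqref{abs} itself in dimension three remains open.
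\end{abstract}

\section{Introduction and main results}
This paper is concerned with traveling waves of the nonlinear Schr\"odinger equation (NLS)
\begin{align}\label{nls}
i\pt_t\Phi+\Delta\Phi+F(|\Phi|^2)\Phi=0
\end{align}
on $\R^N=\R_x\times\R_y^{N-1}$, $N\geq2$, with $|\Phi|\to1$ at infinity. The main example is the Gross--Pitaevskii (GP) equation $F(s)=1-s$, a standard model for superfluids, Bose--Einstein condensates and defocusing optical media. We always assume that
\begin{align}\label{F}
F\in C^\infty([0,\infty)),\quad F(1)=0,\quad F'(1)=-1,\quad F\leq-1\text{ on $[s_0,\infty)$ for some $s_0>1$}.
\end{align}
With this normalization the speed of sound is $\sqrt2$. The ansatz $\Phi=\psi(x+ct,y)$ leads to
\begin{align}\label{tw}
ic\,\pt_x\psi+\Delta\psi+F(|\psi|^2)\psi=0.
\end{align}
By a \textit{traveling wave} of speed $c>0$ we mean a bounded solution of \eqref{tw} with
\begin{align*}
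\E(\psi):=\int_{\R^N}|\nabla\psi|^2+(1-|\psi|^2)^2<\infty.
\end{align*}
For GP, boundedness is automatic \cite{Farina}.

Jones, Putterman and Roberts \cite{JR,JPR} computed branches of traveling waves of GP in dimensions two and three, and predicted that the speeds fill the interval $(0,\sqrt2)$. The rigorous theory began with the slow waves of B\'ethuel and Saut \cite{BS} and the vortex rings of B\'ethuel, Orlandi and Smets \cite{BOS}. Waves of prescribed momentum were constructed in \cite{BGS,CM17}. Mari\c{s} \cite{Maris13} proved existence at every subsonic speed for $N\geq3$ and general $F$. In the plane, Bellazzini and Ruiz \cite{BR} obtained waves of GP for almost every subsonic speed. Their compactness argument for the remaining speeds requires an additional assumption on the vortices.

On the side of non-existence, Gravejat proved that traveling waves of GP are constant if $c>\sqrt2$ \cite{Gr03}, and also if $c=\sqrt2$ and $N=2$ \cite{Gr04}. Mari\c{s} \cite{Maris08} extended both results to a large class of nonlinearities. For $c=\sqrt2$ and $N\geq3$, the papers \cite{Gr04,Maris08} describe how a nonconstant wave would have to behave at infinity, without deciding whether there is one; see also the survey \cite{BGSsurvey}. Chiron and Mari\c{s} \cite{CM14} studied the limit $c\uparrow\sqrt2$. For GP with $N=3$, the action of the ground states tends to zero and their energy diverges. For $N\geq6$ they bounded the action from below, while for $N=4,5$ they left its behavior undecided. Two questions thus remain in the determination of the admissible speeds:
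\begin{itemize}
\item[(i)] Are there nonconstant traveling waves at the speed of sound when $N\geq3$?
\item[(ii)] Is every subsonic speed attained when $N=2$?
\end{itemize}
We know of no earlier answer to either of them. We shall answer (i) for all $N\geq4$ and for some nonlinearities with $N=3$, and (ii) for GP.

Our approach is modeled on Luo's study \cite{Luo22} of the focusing NLS on $\R^d\times\T$ (see also \cite{Luo26}). There the virial functional is replaced by a \textit{semivirial} functional, which is generated by dilating only some of the variables. On its zero set the energy becomes a sum of nonnegative gradient terms. An anisotropic Gagliardo--Nirenberg inequality then prevents minimizing sequences from vanishing, in a situation where the standard inequality does not. For \eqref{tw} the variables are distinguished by the direction of motion. Put $V(s):=\int_s^1F$ and
\begin{align*}
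X(\psi):=\int|\pt_x\psi|^2,\quad Y(\psi):=\int|\nabla_y\psi|^2,\quad
S_c(\psi):=X(\psi)+Y(\psi)+\int V(|\psi|^2)+cP(\psi),
\end{align*}
where $P$ is the momentum defined in Section \ref{notation}. Traveling waves are critical points of the action $S_c$. Dilating in $y$ shows that they lie in the zero set of the semivirial
\begin{align}\label{Q}
Q_c(\psi):=X(\psi)+\frac{N-3}{N-1}Y(\psi)+\int V(|\psi|^2)+cP(\psi)=S_c(\psi)-\frac2{N-1}Y(\psi).
\end{align}
This constraint is older than \cite{Luo22}: it is the one under which Mari\c{s} \cite{Maris13} minimized $S_c$. For $N\geq3$ and $c<\sqrt2$ we write $m_c$ for the minimum, and we call a traveling wave with action $m_c$ a \textit{ground state}. The estimates of \cite{Maris13} rest on a coercivity which is lost at $c=\sqrt2$. Our task is to recover the whole energy from the single quantity $Y$ without it.

The first result shows that the planar non-existence theorem fails in high dimensions.

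\begin{theorem}[Sonic traveling waves]\label{thm sonic}
Let $N\geq4$ and $F(s)=1-s$. Then there is a nonconstant traveling wave of speed $\sqrt2$. Consequently, nonconstant traveling waves of speed $c>0$ exist if and only if $c\leq\sqrt2$.
\end{theorem}

This is a special case of a statement for general $F$. In dimension three we need the condition
\begin{align}\label{D}
F''(1)=3,\qquad F'''(1)<-12.
\end{align}
It holds for instance for the strictly decreasing function $F(s)=(1-s)+\frac32(1-s)^2+3(1-s)^3$.

\begin{theorem}[Sonic ground states]\label{thm ground}
Assume that $N\geq4$, or that $N=3$ and \eqref{D} holds. Then $m_c$ decreases to a limit $m_*>0$ as $c\uparrow\sqrt2$. Every sequence of ground states with speeds $c_n\uparrow\sqrt2$ has a subsequence which converges in $C^\infty_{\rm loc}$, after translations, to a nonconstant traveling wave $\psi_*$ of speed $\sqrt2$. Moreover $S_{\sqrt2}(\psi_*)=m_*$, and no nonconstant traveling wave of speed $\sqrt2$ has smaller action.
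\end{theorem}

In particular, $\inf_{c<\sqrt2}m_c>0$ also in dimensions four and five. Theorem \ref{thm ground} is derived from the following estimate, which applies to all traveling waves, with or without vortices.

\begin{theorem}[Uniform bounds up to the speed of sound]\label{thm bounds}
Assume that $N\geq4$, or that $N=3$ and \eqref{D} holds. For every $\Lambda>0$ there is $C_\Lambda>0$ such that each nonconstant traveling wave of speed $c\in[1,\sqrt2]$ with $S_c(\psi)\leq\Lambda$ satisfies
\begin{align*}
\E(\psi)\leq C_\Lambda,\qquad\|1-|\psi|^2\|_{L^\infty}+\|\nabla\psi\|_{L^\infty}\geq C_\Lambda^{-1}.
\end{align*}
\end{theorem}

Let us explain the role of the dimension. At $c=\sqrt2$, the linearized equation for $\eta=1-|\psi|^2$ has the symbol $|\xi|^2+2|\xi'|^2/|\xi|^2$, where $\xi'$ is dual to $y$. At low frequencies it behaves like the Laplacian in dimension $2N-1$, whose Sobolev exponent is
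\begin{align*}
r_N:=\frac{4N-2}{2N-3}.
\end{align*}
The leading nonlinear term of the action is cubic in $\eta$, and it is quartic under \eqref{D}. Now $r_N<3$ exactly when $N\geq4$, and $r_3<4$. In these cases the sonic problem resembles the zero mass problem of Berestycki and Lions \cite{BL}. For GP with $N=3$ we have $r_3>3$, and Theorem \ref{thm bounds} is false by \cite{CM14}. We do not know whether sonic waves exist in that case.

The proof of Theorem \ref{thm bounds} has three parts:
\begin{itemize}
\item[(i)] We show that $Y$ bounds the measure of the set where $\eta$ is not small. For $N=3$ this uses a version of the semivirial identity on the lines parallel to the motion.
\item[(ii)] We combine the semivirial identities in $x$ and in $y$ to bound $\pt_x\eta$. An anisotropic Sobolev inequality then controls the nonlinear term and excludes vanishing.
\item[(iii)] We recover $\|\eta\|_{L^2}$ from a convolution equation of the kind introduced by Gravejat \cite{Gr03,Gr04}.
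\end{itemize}

In the plane, the identity on lines takes a particularly simple form, and it leads to our last result.

\begin{theorem}[All subsonic speeds in the plane]\label{thm plane}
Let $N=2$ and $F(s)=1-s$. Then for every $c\in(0,\sqrt2)$ there is a nonconstant traveling wave of speed $c$. By \cite{Gr03,Gr04}, no other positive speed occurs.
\end{theorem}

We start from the solutions of \cite{BR}, and we follow that paper in using their Morse index to confine the region where $|\psi|$ is small. The new point is that the semivirial identity on lines forces the wave to be close to the rest state outside a bounded number of disks. The energy created by the vortices in these disks is then comparable to $Y$, however far apart the disks are.

Identities obtained by integrating over slices were studied systematically by Gui \cite{Gui}. Anisotropic integral identities also underlie the non-existence theorems of de Bouard and Saut \cite{dBS} for the KP-II equation and of Lokharu and Nilsson \cite{LN} for three-dimensional gravity waves.

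\subsubsection*{Outline of the paper}
Section \ref{sec identities} contains the semivirial identities. Theorems \ref{thm bounds}, \ref{thm ground} and \ref{thm sonic} are proved in Section \ref{sec sonic}, and Theorem \ref{thm plane} in Section \ref{sec plane}.

\subsection{Notation and definitions}\label{notation}
Points of $\R^N$ are denoted by $z=(x,y)$, and vectors by $v=(v_1,v')$ accordingly. We write $\pt_1=\pt_x$, while $\pt_2,\dots,\pt_N$ are the derivatives in $y$. The scalar product of $\C$ is $\la a,b\ra=\operatorname{Re}(a\bar b)$, and $\|\cdot\|_p$ is the $L^p$-norm. Unless stated otherwise, the constants in $\lesssim$ and $O(\cdot)$ depend only on $N$ and $F$. Further dependence is shown by a subscript. Given $\psi$ and $c\in(0,\sqrt2]$, set
\begin{align*}
\rho:=|\psi|,\quad\eta:=1-\rho^2,\quad j:=\la i\psi,\nabla\psi\ra,\quad w:=j_1-\frac c2\eta,\quad\vare:=\sqrt{2-c^2}.
\end{align*}
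If $\psi=\rho e^{i\theta}$ locally, then $j=\rho^2\nabla\theta$. We also need the effective potential
\begin{align*}
U_c(\eta):=V(1-\eta)-\frac{c^2\eta^2}{4(1-\eta)}.
\end{align*}
For $|\eta|\leq\frac12$, Taylor's formula gives
\begin{align}\label{U}
U_c(\eta)=\frac{\vare^2\eta^2}{4(1-\eta)}+\frac{F''(1)-3}{6}\eta^3-\frac{F'''(1)+12}{24}\eta^4+O(|\eta|^5).
\end{align}

By Lemma \ref{basic} below, traveling waves with $c\leq\sqrt2$ satisfy $\rho^2\leq s_0$. We may therefore modify $F$ on $(s_0+1,\infty)$, keeping \eqref{F}, so that $F$ is bounded. This does not change these waves or their action.

A \textit{phase} of a traveling wave $\psi$ is a function $\Theta\in C^\infty(\R^N;\R)$ such that $\psi=\rho e^{i\Theta}$ outside a compact set. Phases exist because $\rho\to1$ at infinity: for $N\geq3$ the exterior of a ball is simply connected, and for $N=2$ the degree at infinity vanishes since $\nabla\psi\in L^2$. We have $\nabla\Theta\in L^2$, and the vector field
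\begin{align*}
g:=j-\nabla\Theta
\end{align*}
equals $-\eta\nabla\Theta$ near infinity, so that $g\in L^1$. The momentum $P(\psi):=\int g_1$ does not depend on the choice of $\Theta$.

For $N\geq3$ let $\mathcal X:=\{\psi\in1+\dot H^1(\R^N):1-|\psi|\in L^2\}$, where $\dot H^1$ is the completion of $C_c^\infty$. Every traveling wave belongs to $\mathcal X$ after multiplication by a constant of modulus one. As shown in \cite{Maris13}, $P$ extends to $\mathcal X$ by the formula $P(\psi)=\int(j_1-\pt_x\Theta)$, where $\Theta\in\dot H^1$ is any real function for which the integrand is in $L^1$. We define
\begin{align*}
m_c:=\inf\{S_c(\psi):\psi\in\mathcal X\setminus\{1\},\ Q_c(\psi)=0\}.
\end{align*}
We shall use the following two existence results.

\begin{lemma}[Mari\c{s} \cite{Maris13}]\label{maris}
Let $N\geq3$ and $0<c<\sqrt2$, and let $F$ be bounded and satisfy \eqref{F}. Then $0<m_c<\infty$, and $m_c$ is attained by a traveling wave of speed $c$.
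\end{lemma}

For GP, the \textit{Morse index} of a bounded solution $\psi$ is the largest dimension of a real subspace of $C_c^\infty(\R^N;\C)$ on which the form
\begin{align*}
H_\psi(\varphi):=\int|\nabla\varphi|^2-c\la i\pt_x\varphi,\varphi\ra-\eta|\varphi|^2+2\la\psi,\varphi\ra^2
\end{align*}
is negative definite.

\begin{lemma}[Bellazzini--Ruiz {\cite[Thm. 1.1]{BR}}]\label{br}
Let $N=2$ and $F(s)=1-s$. For almost every $c\in(0,\sqrt2)$ there is a nonconstant traveling wave $\psi_c$ of speed $c$ with Morse index at most one. For each $c_0>0$, the action $S_c(\psi_c)$ is bounded uniformly in $c\geq c_0$.
\end{lemma}

We also record an elementary covering lemma.

\begin{lemma}\label{cover}
A set covered by $n$ open balls of radius $R\geq1$ can be covered by at most $n$ open balls $B(a_i,r_i)$ such that $1\leq r_i\leq5^nR$ and the closed balls $\bar B(a_i,2r_i)$ are pairwise disjoint.
\end{lemma}

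\begin{proof}
If $\bar B(a_1,2r_1)$ meets $\bar B(a_2,2r_2)$ and $r_1\geq r_2$, replace $B(a_1,r_1)$ and $B(a_2,r_2)$ by $B(a_1,5r_1)$. This process stops after fewer than $n$ steps.
\end{proof}

For such a family we put $\B:=\bigcup_iB(a_i,2r_i)$, $G:=\R^N\setminus\B$ and $\beta:=|\B|$. We fix a smooth function $\chi:\R^N\to[0,1]$ which vanishes near each $\bar B(a_i,r_i)$, equals one near $G$, and satisfies $|\nabla^k\chi|\lesssim r_i^{-k}$ on $B(a_i,2r_i)$ for $k=1,2$. The empty set is covered by the empty family, and then $\beta=0$.

\section{Semivirial identities}\label{sec identities}
In this section $N\geq2$, and $\psi$ is a traveling wave of speed $c\in(0,\sqrt2]$.

\subsection{Basic properties of traveling waves}
The next lemma is well known, see \cite{Farina,Maris08}.

\begin{lemma}\label{basic}
The wave $\psi$ is smooth, $\eta\to0$ at infinity, $\rho^2\leq s_0$, and $\|\nabla^k\psi\|_\infty\lesssim_k1$ for all $k$. Moreover,
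\begin{gather}
\pt_xw+\diver_yj'=0,\label{mass}\\
\Delta\eta+2cw-\vare^2\eta=f,\qquad f:=-2|\nabla\psi|^2+2\rho^2F(\rho^2)-2\eta.\label{eta}
\end{gather}
\end{lemma}

\begin{proof}
By interior elliptic estimates, $\psi$ is smooth and its derivatives are bounded in terms of $\|\psi\|_\infty$. Thus $\eta\in L^2$ is Lipschitz, and it tends to zero. Pairing \eqref{tw} with $i\psi$ gives \eqref{mass}. Pairing it with $\psi$ gives
\begin{align*}
\tfrac12\Delta\rho^2=|\nabla\psi|^2+cj_1-\rho^2F(\rho^2),
\end{align*}
which is \eqref{eta}. The right-hand side is at least $-(c^2/4+F(\rho^2))\rho^2$, and this is positive where $\rho^2\geq s_0$. Hence $\rho^2$ has no maximum larger than $s_0$.
\end{proof}

\subsection{Global identities and identities on lines}
Let $\Theta$ be a phase of $\psi$. For $k,l\geq2$ define the following functions in $L^1(\R_y^{N-1})$:
\begin{align*}
b(y):=\int_\R|\pt_x\psi|^2+V(\rho^2)+cg_1\,dx,\qquad
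\tau_{kl}(y):=\int_\R2\la\pt_k\psi,\pt_l\psi\ra-\delta_{kl}|\nabla_y\psi|^2\,dx.
\end{align*}
Thus $b(y)$ is the one-dimensional action of $\psi(\cdot,y)$, and $\|\tau_{kl}\|_1\lesssim Y$. Here and below we drop the argument $\psi$ from $X$, $Y$, $S_c$, $P$ and $\E$.

\begin{lemma}\label{identities}
The following statements hold:
\begin{itemize}
\item[(i)] $X=Y+\int V(\rho^2)$ and $S_c=2X+cP=\frac2{N-1}Y$. In particular $Q_c(\psi)=0$.
\item[(ii)] $\int w\,\pt_x\Theta+j'\cdot\nabla_y\Theta=0$.
\item[(iii)] If $N=2$, then $b(y)=\int_\R|\pt_y\psi|^2\,dx$ for almost every $y$.
\item[(iv)] If $N=3$, then $|\{y:|b(y)|>\lambda\}|\lesssim Y/\lambda$ for all $\lambda>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L:=|\nabla\psi|^2+V(\rho^2)+cg_1$ and
\begin{align*}
T_{kl}:=2\la\pt_k\psi,\pt_l\psi\ra+cg_k\delta_{l1}-\delta_{kl}L,\qquad1\leq k,l\leq N.
\end{align*}
Then $T_{kl}\in L^1$. Since $\pt_1g_k-\pt_kg_1=2\la i\pt_1\psi,\pt_k\psi\ra$, we have
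\begin{align}\label{stress}
\sum_l\pt_lT_{kl}=2\la\pt_k\psi,ic\,\pt_x\psi+\Delta\psi+F(\rho^2)\psi\ra=0.
\end{align}
Test \eqref{stress} with $z_k\zeta(z/R)$, where $\zeta\in C_c^\infty$ equals one near the origin, and let $R\to\infty$. This gives $\int T_{kk}=0$ for every $k$. The case $k=1$ yields $X=Y+\int V(\rho^2)$ and $S_c=2X+cP$. The sum over $k\geq2$ yields $2Y=(N-1)S_c$. This proves (i).

By \eqref{mass}, the field $(w,j')\in L^2$ is divergence free. It is therefore orthogonal to $\nabla\Theta\in L^2$, which is (ii).

Next, test \eqref{stress} for $k\geq2$ with $\zeta(x/R)\varphi(y)$, $\varphi\in C_c^\infty$, and let $R\to\infty$. We obtain
\begin{align*}
\pt_kb=\sum_{l\geq2}\pt_l\tau_{kl}
\end{align*}
in the sense of distributions. If $N=2$, then $b-\tau_{22}$ is constant and integrable, and (iii) follows. If $N=3$, then $\hat b=\sum_{k,l}\xi_k\xi_l|\xi'|^{-2}\hat\tau_{kl}$. These multipliers are of weak type $(1,1)$ \cite[Ch. II]{Stein}. We apply this to mollifications of $b$ and $\tau_{kl}$ and pass to the limit to get (iv).
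\end{proof}

At points where $\psi\neq0$, completing the square gives
\begin{align}\label{square}
|\pt_x\psi|^2+V(\rho^2)-c\frac{\eta j_1}{\rho^2}=(\pt_x\rho)^2+\frac{w^2}{\rho^2}+U_c(\eta).
\end{align}
Let $\Omega$ be the open set of those $y$ for which $\psi(\cdot,y)$ has no zero. For $y\in\Omega$ define
\begin{align*}
\nu(y):=\frac1{2\pi}\int_\R\frac{j_1}{\rho^2}-\pt_x\Theta\,dx.
\end{align*}

\begin{lemma}\label{lines}
The function $\nu$ is integer valued and locally constant on $\Omega$, and it vanishes for large $|y|$. For almost every $y\in\Omega$,
\begin{align*}
b(y)=\int_\R(\pt_x\rho)^2+\frac{w^2}{\rho^2}+U_c(\eta)\,dx+2\pi c\,\nu(y).
\end{align*}
\end{lemma}

\begin{proof}
The integrand defining $\nu$ is continuous on $\R\times\Omega$ and vanishes outside a fixed ball. On each line it equals $\pt_x(\theta-\Theta)$, where $\theta$ is a lifting of $\psi/\rho$ along the line. Since $\theta-\Theta\in2\pi\Z$ for large $|x|$, the first claims follow. The formula follows from \eqref{square} and $g_1=-\eta j_1/\rho^2+(j_1/\rho^2-\pt_x\Theta)$.
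\end{proof}

\section{Existence of sonic ground states}\label{sec sonic}
Throughout this section we assume that $N\geq4$, or that $N=3$ and \eqref{D} holds. We also assume $c\in[1,\sqrt2]$. By \eqref{U} there are $\delta_0\in(0,\frac12]$ and $C>0$ such that for $|\eta|\leq\delta_0$
\begin{align}\label{Ulower}
U_c(\eta)\geq\frac{\vare^2}{8}\eta^2-C|\eta|^3\quad(N\geq4),\qquad
U_c(\eta)\geq\frac{\vare^2}{8}\eta^2+C^{-1}\eta^4\quad(N=3).
\end{align}

\subsection{An anisotropic Sobolev inequality}
Define
\begin{align*}
\omega(\xi):=|\xi'|/|\xi|,\qquad\sigma(\xi):=|\xi|^2+\omega(\xi)^2.
\end{align*}
In polar coordinates about the $\xi_1$-axis,
\begin{align}\label{integrable}
\int_{|\xi|\leq1}\sigma^{-s}\,d\xi=C\int_0^1\int_0^\pi\frac{t^{N-1}\sin^{N-2}\vartheta}{(t^2+\sin^2\vartheta)^s}\,d\vartheta\,dt<\infty\qquad\text{for $s<N-\tfrac12$}.
\end{align}
The next inequality takes the place of the Gagliardo--Nirenberg inequality of \cite{Luo22}. Inequalities of this type are familiar from the theory of KP equations \cite{dBS}. What matters is that $\|\pt_x\Theta\|_2$ is absent from the right-hand side.

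\begin{lemma}[Anisotropic Sobolev inequality]\label{sobolev}
Let $r_N<r<\frac{2N}{N-2}$. If $\nabla\Theta\in L^2$ and $\Delta\Theta\in L^2$, then
\begin{align*}
\|\pt_x\Theta\|_r\lesssim_r\|\Delta\Theta\|_2+\|\nabla_y\Theta\|_2.
\end{align*}
\end{lemma}

\begin{proof}
Let $u=\pt_x\Theta$. Since $\omega|\xi_1|\leq|\xi'|$, we have $\int\sigma|\hat u|^2\leq\|\Delta\Theta\|_2^2+\|\nabla_y\Theta\|_2^2$. Define $q$ by $\frac1q=\frac12-\frac1r$. Then $N<q<2N-1$, so $\sigma^{-1/2}\in L^q(\R^N)$ by \eqref{integrable} and $\sigma\geq|\xi|^2$. The Hausdorff--Young and H\"older inequalities give
\begin{equation*}
\|u\|_r\lesssim\|\hat u\|_{r'}\leq\|\sigma^{-1/2}\|_q\|\sigma^{1/2}\hat u\|_2.\qedhere
\end{equation*}
\end{proof}

\subsection{The size of the core}
We next show that the transverse energy controls the region where the wave is not small.

\begin{lemma}\label{core}
Let $\psi$ be a traveling wave and $0<t\leq\delta_0$. Then
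\begin{align*}
|\{|\eta|\geq t\}|\lesssim_tY^{\frac{N-1}{N-3}}\quad(N\geq4),\qquad|\{|\eta|\geq t\}|\lesssim_tY^3\quad(N=3).
\end{align*}
\end{lemma}

\begin{proof}
Recall that $|\nabla\eta|\lesssim1$ and $\|\nabla_y\eta\|_2^2\lesssim Y$.

Let $N\geq4$. Put $\alpha=\frac{N-3}{N-1}$ and $\mu_t(x)=|\{y:|\eta(x,y)|\geq t\}|$. The Sobolev inequality on $\R^{N-1}$ gives $\int\mu_t^\alpha\,dx\lesssim t^{-2}Y$. Since $\eta$ is Lipschitz, $\mu_{t/2}(\tilde x)\geq\mu_t(x)$ whenever $|\tilde x-x|$ is at most a small multiple of $t$. The same inequality at level $t/2$ therefore gives $\sup_x\mu_t^\alpha\lesssim_tY$. Hence
\begin{align*}
\int\mu_t\,dx\leq\sup_x\mu_t^{1-\alpha}\int\mu_t^\alpha\,dx\lesssim_tY^{1/\alpha}.
\end{align*}

Now let $N=3$. The function $M(y):=\sup_x|\eta(x,y)|$ is Lipschitz and tends to zero at infinity. Let $\mathcal O\subset\Omega$ be the unbounded component of $\{M<t\}$. By Lemma \ref{lines} we have $\nu=0$ on $\mathcal O$. Using \eqref{Ulower}, we get for almost every $y\in\mathcal O$
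\begin{align*}
b(y)\gtrsim\int_\R(\pt_x\eta)^2+\eta^4\,dx\gtrsim\int_\R\eta^2|\pt_x\eta|\,dx\gtrsim M(y)^3.
\end{align*}
By Lemma \ref{identities} (iv), the set $D:=\{y\in\mathcal O:M(y)>t/2\}$ thus satisfies $|D|\lesssim_tY$.

Define $\tilde M:=M$ on $\mathcal O$ and $\tilde M:=t$ elsewhere. As $M=t$ on $\pt\mathcal O$, the function $u:=(\tilde M-t/2)_+$ is Lipschitz with compact support, and $|\nabla u|\lesssim1_D$ almost everywhere. The inequality $\|u\|_2\lesssim\|\nabla u\|_1$ on $\R^2$ shows that $\Sigma:=\{\tilde M\geq3t/4\}$ has measure $|\Sigma|\lesssim_tY^2$. For each $x$, the function $(|\eta(x,\cdot)|-3t/4)_+$ vanishes outside $\Sigma$. The same inequality, followed by Cauchy--Schwarz, gives
\begin{align*}
\int_{\R^2}(|\eta|-3t/4)_+^2\,dy\lesssim|\Sigma|\int_{\R^2}|\nabla_y\eta|^2\,dy.
\end{align*}
Integrating in $x$ proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm bounds}}
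\begin{proof}[Proof of Theorem \ref{thm bounds}]
Let $\psi$ be a nonconstant traveling wave with $S_c\leq\Lambda$. By Lemma \ref{identities} (i) we have $Y\lesssim\Lambda$. Also $Y>0$, because a wave of finite energy which does not depend on $y$ is constant. Let $\delta\in(0,\delta_0]$. For $N=3$ we take $\delta=\delta_0$, and for $N\geq4$ we fix $\delta=\delta(N,F)$ in Step 3. Until then, implicit constants do not depend on $\delta$.

\subsubsection*{Step 1: Choice of the phase}
Take a maximal subset of $\{|\eta|\geq\delta\}$ whose points are at mutual distance at least one. Around these points there are disjoint balls, of a radius depending only on $\delta$, on which $|\eta|\geq\delta/2$. By Lemma \ref{core}, the number of points is bounded in terms of $\delta$ and $\Lambda$. We apply Lemma \ref{cover} to the unit balls centered at these points and obtain $\B$, $G$, $\chi$ with
\begin{align}\label{beta}
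\beta\leq C(\delta,\Lambda).
\end{align}
The complement of $\bigcup_i\bar B(a_i,r_i)$ is simply connected, and $|\eta|<\delta$ on it. So $\psi=\rho e^{i\theta}$ there, with $|\nabla\theta|+|\nabla^2\theta|\lesssim1$. Let $\theta_i$ be a value of $\theta$ on the annulus $\{r_i<|z-a_i|<2r_i\}$, so that $|\theta-\theta_i|\lesssim r_i$ on this annulus. Define $\Theta:=\theta$ on $G$ and $\Theta:=\theta_i+\chi(\theta-\theta_i)$ on $B(a_i,2r_i)$. Then $\Theta$ is a phase, and $|\nabla\Theta|+|\nabla^2\Theta|\lesssim1$. On $G$ we have
\begin{align}\label{onG}
|\eta|<\delta,\qquad j=\rho^2\nabla\Theta,\qquad g=-\eta\nabla\Theta,\qquad w=\rho^2\pt_x\Theta-\frac c2\eta.
\end{align}
All integrands below are bounded, so $\B$ contributes $O(\beta)$ to each integral.

\subsubsection*{Step 2: A bound for the longitudinal derivative}
We claim that
\begin{align}\label{derivatives}
\|\nabla\eta\|_2^2+\|\nabla_y\Theta\|_2^2+\|\Delta\Theta\|_2^2\lesssim Y+\beta.
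\end{align}
This is clear for $\nabla_y\eta$ and $\nabla_y\Theta$. By \eqref{onG}, on $G$ we have $2|\pt_x\psi|^2+cg_1=2(\pt_x\rho)^2+2w\,\pt_x\Theta$. Hence Lemma \ref{identities} (i) and (ii) give
\begin{align*}
2\int_G(\pt_x\rho)^2=S_c-2\int w\,\pt_x\Theta+O(\beta)=\frac2{N-1}Y+2\int j'\cdot\nabla_y\Theta+O(\beta)\lesssim Y+\beta.
\end{align*}
This bounds $\pt_x\eta$. Finally, \eqref{mass} reads $\rho^2\Delta\Theta=\frac c2\pt_x\eta+\nabla\eta\cdot\nabla\Theta$ on $G$. So $|\Delta\Theta|\lesssim|\nabla\eta|$ on $G$, and \eqref{derivatives} follows.

\subsubsection*{Step 3: Use of the semivirial constraint}
By \eqref{Q}, \eqref{square} and \eqref{onG}, the identity $Q_c(\psi)=0$ becomes
\begin{align}\label{constraint}
\int_G\Big((\pt_x\rho)^2+\frac{w^2}{\rho^2}+U_c(\eta)\Big)+\frac{N-3}{N-1}Y=O(\beta).
\end{align}
If $N=3$, then \eqref{Ulower} gives at once
\begin{align}\label{three}
\|w\|_2^2+\vare^2\|\eta\|_2^2+\|\eta\|_4^4\lesssim\beta.
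\end{align}
Let $N\geq4$ and $I:=\int_G|\eta|^3<\infty$. From \eqref{constraint} and \eqref{Ulower},
\begin{align*}
Y+\|w\|_2^2+\vare^2\|\eta\|_2^2\lesssim I+\beta.
\end{align*}
On $G$ we have $|\eta|\lesssim|\pt_x\Theta|+|w|$ and $|\eta|<\delta$. Therefore
\begin{align*}
I\lesssim\int_G\eta^2|\pt_x\Theta|+\int_G\eta^2|w|
\leq I^{2/3}\|\pt_x\Theta\|_3+\delta^{1/2}I^{1/2}\|w\|_2
\lesssim I^{2/3}\|\pt_x\Theta\|_3+\delta^{1/2}(I+\beta).
\end{align*}
We now fix $\delta$ so small that the term $\delta^{1/2}I$ can be absorbed. Then $I\lesssim\|\pt_x\Theta\|_3^3+\beta$. Since $r_N<3$, we can choose $r$ with $r_N<r<\min\{3,\frac{2N}{N-2}\}$. Lemma \ref{sobolev} and \eqref{derivatives} yield
\begin{align}\label{four}
Y+\|w\|_2^2+\vare^2\|\eta\|_2^2+\|\eta\|_3^3\lesssim\beta+\|\pt_x\Theta\|_\infty^{3-r}(Y+\beta)^{r/2}.
\end{align}

Put $\kappa=2$ if $N\geq4$ and $\kappa=3$ if $N=3$. By \eqref{beta}, \eqref{derivatives}, \eqref{three} and \eqref{four}, in both cases
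\begin{align}\label{summary}
\beta+\|\nabla\eta\|_2+\|j'\|_2+\|\nabla_y\Theta\|_2+\|w\|_2+\vare\|\eta\|_2+\|\eta\|_{\kappa+1}\lesssim_\Lambda1.
\end{align}
As $\eta$ is bounded, the same bound holds for $\|\eta\|_p$ with any $p\geq\kappa+1$.

\subsubsection*{Step 4: Non-vanishing}
If $\|\eta\|_\infty\geq\delta$, the lower bound in the theorem holds. Otherwise $\beta=0$. For $N=3$, \eqref{three} then gives $\eta=w=0$. So $\pt_x\psi=0$ and $\psi$ is constant, a contradiction. For $N\geq4$, \eqref{four} gives
\begin{align*}
1\lesssim\|\pt_x\Theta\|_\infty^{3-r}\,Y^{r/2-1}.
\end{align*}
Since $2<r<3$ and $Y\lesssim\Lambda$, we conclude that $\|\pt_x\psi\|_\infty\gtrsim\|\pt_x\Theta\|_\infty\gtrsim_\Lambda1$.

\subsubsection*{Step 5: The energy bound}
On $G$ we have
\begin{align}\label{gradient}
|\nabla\psi|^2=\frac{|\nabla\eta|^2}{4\rho^2}+\frac{|j'|^2+(w+\frac c2\eta)^2}{\rho^2}.
\end{align}
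In view of \eqref{summary}, it only remains to bound $\|\eta\|_2$.

The field $(w,j')=\nabla\Theta+g-\frac c2\eta e_1$ is divergence free. Its Fourier transform is therefore the projection of $\hat g-\frac c2\hat\eta e_1$ onto $\xi^\perp$, and in particular
\begin{align*}
\hat w=\omega^2\Big(\hat g_1-\frac c2\hat\eta\Big)-\frac{\xi_1\,\xi'\cdot\widehat{g'}}{|\xi|^2}.
\end{align*}
We insert this into \eqref{eta} and find
\begin{align*}
(|\xi|^2+\vare^2+c^2\omega^2)\hat\eta=-\hat f+2c\,\omega^2\hat g_1-2c\,\frac{\xi_1\,\xi'\cdot\widehat{g'}}{|\xi|^2}.
\end{align*}
Since $c\geq1$, it follows that
\begin{align}\label{fourier}
|\hat\eta|\lesssim\sigma^{-1}|\hat f|+|\hat g_1|+\sigma^{-1/2}|\widehat{g'}|.
\end{align}
The region $|\xi|\geq1$ contributes at most $\|\nabla\eta\|_2$ to $\|\eta\|_2$. We estimate the three terms of \eqref{fourier} in $L^2(B_1)$, where $B_1=\{|\xi|\leq1\}$.

On $G$ we have $|g_1|\lesssim\eta^2+|w|$ and $|g'|=|\eta||\nabla_y\Theta|$. So \eqref{summary} gives $\|g_1\|_2+\|g'\|_{4/3}\lesssim_\Lambda1$. By \eqref{integrable} we have $\sigma^{-1/2}\in L^4(B_1)$, and by Hausdorff--Young $\|\widehat{g'}\|_4\lesssim_\Lambda1$. Thus the last two terms of \eqref{fourier} are bounded in $L^2(B_1)$.

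For the first term we use \eqref{gradient} and $\rho^2F(\rho^2)=\eta+(\frac12F''(1)-1)\eta^2+O(|\eta|^3)$. They show that on $G$
\begin{align*}
f=(F''(1)-3)\eta^2+O\big(|\nabla\eta|^2+|j'|^2+w^2+\vare^2\eta^2+|\eta||w|+|\eta|^3\big).
\end{align*}
By \eqref{summary}, and by \eqref{D} if $N=3$, we can therefore write $f=f_1+f_2$ with
\begin{align*}
\|f_1\|_1\lesssim_\Lambda1,\qquad|f_2|\lesssim|\eta||w|+|\eta|^\kappa.
\end{align*}
The H\"older and Hausdorff--Young inequalities together with \eqref{integrable} give
\begin{align}\label{smoothing}
\|\sigma^{-1}\hat u\|_{L^2(B_1)}\lesssim_p\|u\|_p\qquad\text{whenever}\quad\frac12+\frac2{2N-1}<\frac1p\leq1.
\end{align}
We apply \eqref{smoothing} to $f_1$ with $p=1$. For $f_2$ and $N\geq4$ we take $p=\frac54$, which is admissible because $\frac45>\frac{11}{14}$. Then
\begin{align*}
\|f_2\|_{5/4}\lesssim\|\eta\|_{10/3}\|w\|_2+\|\eta\|_2^{4/5}\|\eta\|_3^{6/5}\lesssim_\Lambda1+\|\eta\|_2^{4/5}.
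\end{align*}
For $N=3$ we take $p=\frac{12}{11}$, which is admissible because $\frac{11}{12}>\frac9{10}$. Then
\begin{align*}
\|f_2\|_{12/11}\lesssim\|\eta\|_2^{2/3}\|\eta\|_4^{1/3}\|w\|_2+\|\eta\|_2^{2/3}\|\eta\|_4^{7/3}\lesssim_\Lambda\|\eta\|_2^{2/3}.
\end{align*}
In both cases $\|\eta\|_2\lesssim_\Lambda1+\|\eta\|_2^{4/5}$. Since $\|\eta\|_2$ is finite, this gives $\|\eta\|_2\lesssim_\Lambda1$.
\end{proof}

\subsection{Proof of Theorems \ref{thm ground} and \ref{thm sonic}}
\begin{proof}[Proof of Theorem \ref{thm ground}]
For $\psi\in\mathcal X$ and $\lambda>0$ let $\psi^\lambda(x,y):=\psi(x/\lambda,y)$. Then $Y(\psi^\lambda)=\lambda Y(\psi)$ and
\begin{align}\label{scaling}
Q_c(\psi^\lambda)=\lambda^{-1}X(\psi)+\lambda\Big(\frac{N-3}{N-1}Y(\psi)+\int V(|\psi|^2)\Big)+cP(\psi).
\end{align}

\subsubsection*{Step 1: Monotonicity of $c\mapsto m_c$}
Let $0<c<\tilde c<\sqrt2$, and let $\psi$ be a ground state of speed $c$. The reflection $x\mapsto-x$ changes the sign of $P$ and preserves the other terms of $Q_c$. So either $\psi$ or its reflection, which we call $\phi$, satisfies $Q_{\tilde c}(\phi)\leq Q_c(\psi)=0$. Since $X(\phi)>0$, \eqref{scaling} shows that $Q_{\tilde c}(\phi^\lambda)\to+\infty$ as $\lambda\to0$. Hence $Q_{\tilde c}(\phi^\lambda)=0$ for some $\lambda\in(0,1]$, and by \eqref{Q}
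\begin{align*}
m_{\tilde c}\leq\frac{2\lambda}{N-1}Y(\psi)\leq m_c.
\end{align*}
Thus $m_*:=\lim_{c\uparrow\sqrt2}m_c$ exists, and $m_c\leq m_1$ for $c\in[1,\sqrt2)$.

\subsubsection*{Step 2: Passage to the limit}
Let $\psi_n$ be ground states with speeds $c_n\uparrow\sqrt2$. They exist by Lemma \ref{maris}. We apply Theorem \ref{thm bounds} with $\Lambda=m_1$. After translations we have
\begin{align*}
\E(\psi_n)\leq C,\qquad|1-|\psi_n(0)|^2|+|\nabla\psi_n(0)|\geq C^{-1}.
\end{align*}
By Lemma \ref{basic}, a subsequence converges in $C^\infty_{\rm loc}$ to a bounded solution $\psi_*$ of \eqref{tw} with $c=\sqrt2$. Fatou's lemma gives $\E(\psi_*)<\infty$. A constant of finite energy has modulus one, so the lower bound at the origin shows that $\psi_*$ is not constant. By Lemma \ref{identities} (i) and Fatou's lemma,
\begin{align*}
0<S_{\sqrt2}(\psi_*)=\frac2{N-1}Y(\psi_*)\leq\liminf_{n\to\infty}\frac2{N-1}Y(\psi_n)=m_*.
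\end{align*}

\subsubsection*{Step 3: Minimality}
Let $\psi$ be any nonconstant traveling wave of speed $\sqrt2$. We may assume $\psi\in\mathcal X$. By Lemma \ref{identities} (i), the right-hand side of \eqref{scaling} vanishes at $(\lambda,c)=(1,\sqrt2)$, and its $\lambda$-derivative there equals $-\frac2{N-1}Y(\psi)\neq0$. By the implicit function theorem there are $\lambda(c)\to1$, as $c\uparrow\sqrt2$, with $Q_c(\psi^{\lambda(c)})=0$. Hence $m_c\leq\lambda(c)S_{\sqrt2}(\psi)$, and in the limit $m_*\leq S_{\sqrt2}(\psi)$. Taking $\psi=\psi_*$ gives $S_{\sqrt2}(\psi_*)=m_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sonic}]
The function $F(s)=1-s$ satisfies \eqref{F} with $s_0=2$, so Theorem \ref{thm ground} provides a sonic wave. The speeds $c<\sqrt2$ occur by Lemma \ref{maris}, and the speeds $c>\sqrt2$ are excluded by \cite{Gr03}.
\end{proof}

\section{Traveling waves in the plane}\label{sec plane}
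From now on $N=2$ and $F(s)=1-s$. Then
\begin{align*}
U_c(\eta)=\frac{\eta^2}{2\rho^2}\Big(\rho^2-\frac{c^2}2\Big),\qquad f=-2|\nabla\psi|^2-2\eta^2.
\end{align*}

\subsection{Stable one-dimensional solutions}
The following lemma is a form of the Eckhaus stability criterion; compare \cite{BR}. We include a proof.

\begin{lemma}\label{stable}
Let $\psi$ be a bounded solution of \eqref{tw} on $\R^2$ which does not depend on $y$, and assume $H_\psi\geq0$ on $C_c^\infty(\R^2)$. Then $\rho$ and $j_1$ are constant, and $\rho^2\geq\frac23(1+\frac{c^2}4)$.
\end{lemma}

\begin{proof}
We first note a fact about operators $A=-\pt_x^2+W$ on $\R$ with $W$ smooth and real: if $A\geq0$, then a bounded real solution $u\not\equiv0$ of $Au=0$ has no zero. Indeed, suppose $u(0)=0$, so that $u'(0)\neq0$. Let $u_R:=1_{x>0}\,\zeta(x/R)u$, with $\zeta$ as in the proof of Lemma \ref{identities}. Then $(Au_R,u_R)=O(1/R)$. The Cauchy--Schwarz inequality for the nonnegative form of $A$ gives $(Au_R,\varphi)\to0$ for each $\varphi\in C_c^\infty$. But $(Au_R,\varphi)=-u'(0)\varphi(0)$ for large $R$, a contradiction.

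Put $a=1+c^2/4$ and $\Psi=e^{icx/2}\psi$. Then $\Psi''+(a-|\Psi|^2)\Psi=0$. We test $H_\psi$ with $e^{-icx/2}\phi(x)\zeta(y/R)$, divide by $R$ and let $R\to\infty$. This gives
\begin{align}\label{1d}
\int_\R|\phi'|^2-(a-|\Psi|^2)|\phi|^2+2\la\Psi,\phi\ra^2\,dx\geq0
\end{align}
for all compactly supported $\phi\in H^1(\R;\C)$.

Suppose that $\Psi$ has a zero. By uniqueness for the ODE, $\Psi=e^{i\vartheta_0}u$ with $u$ real. Taking $\phi\in ie^{i\vartheta_0}\R$ in \eqref{1d} shows that $-\pt_x^2-a+u^2\geq0$. The fact above forces $u\equiv0$. Then $-\pt_x^2-a\geq0$, which is false.

Hence $\Psi=\rho e^{i\vartheta}$ with $\rho>0$. The quantity $J=\rho^2\vartheta'$ is constant, and
\begin{align*}
\rho''=h(\rho),\qquad h(\rho):=J^2\rho^{-3}-a\rho+\rho^3.
\end{align*}
If $J\neq0$, then $\rho$ is bounded away from zero, since $|J|\leq\rho|\Psi'|$. For $\phi=(p+i\rho q)e^{i\vartheta}$ with real $p$ and $q$, an integration by parts turns \eqref{1d} into
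\begin{align*}
\int_\R(p')^2+h'(\rho)p^2+(\rho q'+2\vartheta'p)^2\,dx\geq0.
\end{align*}
Given $p\in C_c^\infty$, let $q(x)=-\int_{-\infty}^x2\vartheta'p/\rho$ up to the right end of the support of $p$. From there let $q$ return linearly to zero on an interval of length $R$. The last term contributes $O(1/R)$, so $-\pt_x^2+h'(\rho)\geq0$.

This operator annihilates the bounded function $\rho'$. So $\rho$ is constant or strictly monotone. In the second case its limits $\rho_\pm$ are zeros of $h$ with $\int_{\rho_-}^{\rho_+}h=0$, and $h$ has a third zero between them. This is impossible, because $h$ has at most two nonnegative zeros. Thus $\rho$ is constant, and so is $j_1=J-\frac c2\rho^2$. Finally $h(\rho)=0$ gives $0\leq h'(\rho)=6\rho^2-4a$.
\end{proof}

\subsection{Smallness outside finitely many disks}
Fix $0<c_1<c_2<\sqrt2$ and $\Lambda>0$. Let $\mathcal W$ be the set of traveling waves with speed in $[c_1,c_2]$, Morse index at most one and $Y\leq\Lambda$. In the rest of the paper, constants may depend on $c_1$, $c_2$ and $\Lambda$.

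\begin{lemma}\label{disks}
For every $\delta>0$ there are $n$ and $R$ such that, for each $\psi\in\mathcal W$, the set $\{|\eta|+|\nabla\psi|\geq\delta\}$ is covered by at most $n$ disks of radius $R$.
\end{lemma}

\begin{proof}
For $R\geq1$, call a point $z$ \textit{$R$-regular} for $\psi$ if $H_\psi\geq0$ on $C_c^\infty(B(z,R))$ and $\int_{B(z,R)}|\pt_y\psi|^2\leq1/R$. Among pairwise disjoint disks of radius $R$, the first condition fails for at most one, and the second for at most $\Lambda R$. So the points which are not $R$-regular are covered by at most $1+\Lambda R$ disks of radius $2R$. It therefore suffices to find $R$ such that $|\eta|+|\nabla\psi|<\delta$ at all $R$-regular points of all $\psi\in\mathcal W$.

We shall use twice the following observation. Let $\psi_n\in\mathcal W$, and let $z_n$ be $R_n$-regular for $\psi_n$ with $R_n\to\infty$. Then, by Lemma \ref{basic}, along a subsequence the speeds converge and $\psi_n(z_n+\cdot)$ converges in $C^\infty_{\rm loc}$ to a solution as in Lemma \ref{stable}.

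\subsubsection*{Step 1: A bound on lines}
We have $\frac23(1+\frac{c^2}4)-\frac{c^2}2=\frac{2-c^2}3\geq2\gamma$, where $\gamma:=\frac{2-c_2^2}6$. By the observation and Lemma \ref{stable}, there is $R_0$ such that
\begin{align*}
\rho^2\geq\frac{c^2}2+\gamma,\qquad\text{and hence}\qquad U_c(\eta)\gtrsim\eta^2,
\end{align*}
at all $R_0$-regular points of all $\psi\in\mathcal W$. Cover the remaining points by disks $B(a_i,r_i)$ as in Lemma \ref{cover}. Their number and radii are bounded. Let $Z\subset\R$ be the projection of their closures to the $y$-axis. Then $|Z|\leq C_0$, with $C_0$ independent of $\psi$.

Let $y\notin Z$. The field $j/\rho^2-\nabla\Theta$ is curl free outside the disks and vanishes near infinity. We apply Stokes' theorem in the half plane above the line $\R\times\{y\}$, with the disks removed. This gives
\begin{align*}
2\pi|\nu(y)|\leq\sum_i\int_{\pt B(a_i,r_i)}\frac{|j|}{\rho^2}\lesssim1.
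\end{align*}
Lemma \ref{lines} and the semivirial identity of Lemma \ref{identities} (iii) now yield, for almost every $y\notin Z$,
\begin{align*}
\int_\R\eta^2+w^2\,dx\lesssim b(y)-2\pi c\,\nu(y)\lesssim1+\int_\R|\pt_y\psi|^2\,dx.
\end{align*}
Consequently, for every interval $I$ of length $C_0+1$,
\begin{align}\label{strip}
|I\setminus Z|\geq1,\qquad\int_{\R\times(I\setminus Z)}\eta^2+w^2\lesssim1.
\end{align}

\subsubsection*{Step 2: Exclusion of plane waves}
Suppose that there are $\psi_n\in\mathcal W$ and $n$-regular points $z_n$ at which $|\eta_n|+|\nabla\psi_n|\geq\delta$. After translations, $z_n=0$. A subsequence converges locally uniformly, with its derivatives, to a solution $\psi$ as in Lemma \ref{stable}. For this solution $\eta$ and $w$ are constants. We use \eqref{strip} for $\psi_n$ with $I=[0,C_0+1]$, restrict the integral to $|x|\leq\ell$, and let $n\to\infty$. This gives $2\ell(\eta^2+w^2)\lesssim1$ for every $\ell>0$. Hence $\eta=w=0$, and $\psi$ is a constant of modulus one. This contradicts $|\eta(0)|+|\nabla\psi(0)|\geq\delta$.
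\end{proof}

\subsection{Proof of Theorem \ref{thm plane}}
We can now prove the planar counterpart of Theorem \ref{thm bounds}.

\begin{lemma}\label{planar bounds}
There are $C,\delta>0$ such that every nonconstant $\psi\in\mathcal W$ satisfies $\E(\psi)\leq C$ and $\sup(|\eta|+|\nabla\psi|)\geq\delta$.
\end{lemma}

\begin{proof}
Let $\delta\in(0,\frac12]$. The implicit constants in this proof do not depend on $\delta$. By Lemmas \ref{disks} and \ref{cover}, we cover $\{|\eta|+|\nabla\psi|\geq\delta\}$ by disks and obtain $\B$, $G$, $\chi$ with $\beta\leq C(\delta)$. Define
\begin{align*}
v:=\chi\frac j{\rho^2},\qquad e:=j-v,\qquad\mu:=\pt_1v_2-\pt_2v_1.
\end{align*}
Then $v\in L^2$, and $e=-\eta v$ on $G$. The function $\mu$ is bounded and vanishes on $G$. Hence
\begin{align}\label{errors}
\|f\|_2^2+\|e\|_2^2\lesssim\delta^2\E+\beta,\qquad\|\mu\|_1\lesssim\beta,\qquad\|v_2\|_2^2\lesssim Y.
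\end{align}
Equations \eqref{eta} and \eqref{mass} read
\begin{align*}
(2+|\xi|^2)\hat\eta=2c\,\hat j_1-\hat f,\qquad\xi\cdot\hat j=\frac c2\xi_1\hat\eta.
\end{align*}
The first of them gives $\|\eta\|_{H^1}\lesssim\|v\|_2+\|e\|_2+\|f\|_2$. Since $|\nabla\psi|\lesssim|\nabla\eta|+|v|$ on $G$, we get
\begin{align}\label{Ev}
\E\lesssim\|v\|_2^2+\delta^2\E+\beta.
\end{align}
Let $\alpha(\xi):=1-c^2/(2+|\xi|^2)\in[1-c_2^2/2,1]$. Eliminating $\hat\eta$, we see that
\begin{align*}
h:=\alpha\xi_1\hat v_1+\xi_2\hat v_2\qquad\text{satisfies}\qquad|h|\lesssim|\xi|(|\hat f|+|\hat e|).
\end{align*}
Together with $\hat\mu=i(\xi_1\hat v_2-\xi_2\hat v_1)$, the definition of $h$ gives
\begin{align}\label{solve}
(\alpha\xi_1^2+\xi_2^2)\hat v_1=\xi_1h+i\xi_2\hat\mu,\qquad(\alpha\xi_1^2+\xi_2^2)\hat v_2=\xi_2h-i\alpha\xi_1\hat\mu.
\end{align}
Put $K_l:=\int\xi_l^2|\xi|^{-4}|\hat\mu|^2\,d\xi$ for $l=1,2$. These integrals are finite because $|\hat\mu|\leq|\xi||\hat v|$. From \eqref{solve},
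\begin{align}\label{K}
\|v_1\|_2^2\lesssim K_2+\|f\|_2^2+\|e\|_2^2,\qquad K_1\lesssim\|v_2\|_2^2+\|f\|_2^2+\|e\|_2^2.
\end{align}
The kernel $(\xi_1^2-\xi_2^2)|\xi|^{-4}$ is homogeneous of degree $-2$, smooth away from the origin, and has mean zero on circles. So the Fourier transforms of its restrictions to the annuli $\{t<|\xi|<1/t\}$ are uniformly bounded \cite[Ch. II]{Stein}. Writing $|\hat\mu|^2$ as a double integral and letting $t\to0$, we obtain
\begin{align}\label{equipartition}
|K_1-K_2|\lesssim\|\mu\|_1^2.
\end{align}
Combining \eqref{errors}, \eqref{Ev}, \eqref{K} and \eqref{equipartition} yields
\begin{align*}
\E\lesssim Y+\beta+\beta^2+\delta^2\E.
\end{align*}
For small $\delta$ the last term is absorbed, and the energy bound follows.

If $|\eta|+|\nabla\psi|<\delta$ everywhere, then $\beta=0$ and $\mu=0$. In this case \eqref{solve} gives $\|v\|_2^2\lesssim\delta^2\E$, and \eqref{Ev} gives $\E\lesssim\delta^2\E$. For small $\delta$ this forces $\E=0$.
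\end{proof}

\begin{proof}[Proof of Theorem \ref{thm plane}]
Let $c\in(0,\sqrt2)$, and choose $0<c_1<c<c_2<\sqrt2$. By Lemma \ref{br} there are nonconstant traveling waves $\psi_n$ with speeds tending to $c$, bounded action and Morse index at most one. By Lemma \ref{identities} (i) their action equals $2Y(\psi_n)$. So $\psi_n\in\mathcal W$ for a suitable $\Lambda$ and all large $n$. By Lemma \ref{planar bounds}, after translations,
\begin{align*}
\E(\psi_n)\leq C,\qquad|1-|\psi_n(0)|^2|+|\nabla\psi_n(0)|\geq\delta/2.
\end{align*}
By Lemma \ref{basic}, a subsequence converges in $C^\infty_{\rm loc}$ to a bounded solution of \eqref{tw} with speed $c$. It has finite energy by Fatou's lemma, and the lower bound at the origin shows that it is not constant.
\end{proof}

\end{document}
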